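\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\proof}{{\bf Proof: }}
\newcommand{\remark}{{\bf Remark: }}
\newcommand{\example}{{\bf Example: }}
\newcommand{\hb}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\C}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\m}{{\bf m}}
\newcommand{\n}{{\bf n}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\End}{{\rm End}}
\newcommand{\rk}{{\rm rk}\,}
\newcommand{\gr}{{\rm gr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{\bf Stable parabolic bundles, convolution algebras and canonical bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An explicit parabolic vector bundle on the projective line is attached to each
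monomial in the vertices of a quiver without loops. Morphisms between these
bundles compute the extension groups between the corresponding direct image
complexes. Simple perverse sheaves correspond to stable bundles, and the
perverse filtration corresponds to the Harder--Narasimhan filtration, for which
a closed formula is obtained. This yields a non-recursive construction of
Lusztig's canonical basis by linear algebra, and an embedding of this basis into
the unitary dual of a free product of groups of order two. The convolution
algebras of Reineke's desingularizations are described by polynomial matrices
in one variable.
\end{abstract}

\parindent0pt

\section{Introduction}

Lusztig's canonical basis consists of the simple perverse sheaves occurring in
direct images from varieties of flags of quiver representations (\cite{Lu}).
For Dynkin quivers, M.~Reineke singled out those varieties of flags which
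desingularize the orbit closures, and proposed to build a Springer theory on
them (\cite{Re}). He obtained a finite dimensional convolution algebra $A_M$
for each orbit, proved that its decomposition numbers are coefficients of the
canonical basis, and asked for an algebraic description of $A_M$. In classical
Springer theory, the direct image is decomposed by means of the Weyl group. For
quivers no such group is at hand.\\[1ex]
We show that the decomposition is governed by the stability of parabolic vector
bundles on the projective line. The results hold for all quivers without loops,
and thus for the canonical bases of all symmetric Kac--Moody algebras.\\[1ex]
The bundles are constructed in section 2. The line has one marked point for
each matrix entry of a representation. The bundle of a monomial is trivial on
the affine line, with a basis indexed by the coordinate flags, and its parabolic
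structure records which matrix units preserve which flags.\\[1ex]
In section 3, this construction is extended to a fully faithful functor on the
additive category generated by the direct images, taken equivariantly for a
two-dimensional torus.\\[1ex]
Section 4 contains the main result: the functor takes simple perverse sheaves to
stable bundles of slope zero. It follows that the perverse filtration is the
Harder--Narasimhan filtration. The latter is expressed through the relative
position of two explicit flags in a vector space.\\[1ex]
The consequences for canonical bases are drawn in section 5. The base change
coefficients from monomials become multiplicities of stable bundles, and a
monomial belongs to the canonical basis if and only if its bundle is stable. The
theorem of Mehta and Seshadri then gives a correspondence of Springer type, which
attaches an irreducible unitary representation of a fixed group to each orbit of
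a given dimension vector. In section 6, the algebras $A_M$ are determined.\\[1ex]
We indicate the relation to earlier work. By \cite{VV} and \cite{Ro}, the
equivariant convolution algebra of all complete flags is the
Khovanov--Lauda--Rouquier algebra (\cite{KL}), so that $A_M$ can be obtained from
it by a truncation and a central reduction. The description given here is of a
different kind and does not use this result. Section 3 is modelled on the
structure theorems of Soergel and Ginzburg (\cite{So}, \cite{Gi}). Its method,
localization in codimension one, goes back to \cite{CS} and is used in a similar
way in \cite{AJS} and \cite{BM}. A convolution algebra is described as an
intersection of two algebras conjugate under an Euler class in Teleman's work on
Coulomb branches (\cite{Te}). The local Hodge theory needed in section 4 is that
of \cite{BL} and \cite{Wi}, and a description of perverse filtrations by
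Lefschetz operators is due to de Cataldo and Migliorini (\cite{dCM}). The passage
to parabolic bundles and the stability theorem seem to be new.\\[1ex]
The results have two limitations. They use the decomposition theorem and do not
give a new proof of it. And they determine the canonical basis and the algebras
$A_M$ by linear equations; we obtain neither a counting rule for the
coefficients nor a general presentation of $A_M$ by generators and relations.

\section{Construction of parabolic bundles}\label{const}

We first fix the notation, following \cite{Re}. Varieties are defined over $\C$,
and sheaves and cohomology have complex coefficients unless otherwise
stated.\\[1ex]
Let $Q$ be a finite quiver without loops, with vertices $I$ and arrows $Q_1$, and
let $d\in{\bf N}I$. Choose disjoint sets $J_i$ with $d_i$ elements, and let $J$
be their union. The $I$-graded space $\C^J$ has a basis $(e_b)_{b\in J}$. The
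group $G_d=\prod_i{\rm GL}(\C^{J_i})$ acts on
$$R=R_d=\bigoplus_{\alpha:i\rightarrow j}\Hom(\C^{J_i},\C^{J_j}).$$
A basis of $R$ is given by the set $\Xi$ of matrix units $\chi=(\alpha,b,c)$,
where $\alpha:i\rightarrow j$, $b\in J_i$, $c\in J_j$, and $\chi$ maps $e_b$ to
$e_c$.\\[1ex]
A monomial of weight $d$ is a pair $\m=((i_1,\ldots,i_\nu),(a_1,\ldots,a_\nu))$
such that $\sum_ka_ki_k=d$. Let ${\cal F}_\m$ be the variety of graded flags
$\C^J=F^0\supset\ldots\supset F^\nu=0$ in which $F^{k-1}/F^k$ has dimension
vector $a_ki_k$. The pairs consisting of a flag and a representation preserving
it form a homogeneous subbundle $X_\m$ of the trivial bundle
${\cal F}_\m\times R$. The projection $\pi_\m:X_\m\rightarrow R$ is projective,
and $\pi_\m^{-1}(0)$ is the zero section.\\[1ex]
Denote by $\Omega_\m$ the set of maps $w:J\rightarrow\{1,\ldots,\nu\}$ such that
$w^{-1}(k)$ consists of $a_k$ elements of $J_{i_k}$ for all $k$. We identify $w$
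with the coordinate flag in which $F^k$ is spanned by the $e_b$ with $w(b)>k$.
The fibre $Y_w$ of $X_\m$ over $w$ has the basis
$$\Xi_w=\{(\alpha,b,c)\in\Xi\, :\, w(b)<w(c)\}.$$
We fix pairwise distinct integers $\xi_b$ for $b\in J$, and integers
$\gamma_\alpha$ for $\alpha\in Q_1$, such that the numbers
$$z_\chi=\xi_b-\xi_c+\gamma_\alpha\quad\mbox{for }\chi=(\alpha,b,c)\in\Xi$$
are pairwise distinct. This excludes only finitely many hyperplanes. Let
$S=\C[s,t]$, graded by $\deg s=\deg t=2$, and put
$$E=\prod_{\chi\in\Xi}(t-z_\chi s).$$
We use $z=t/s$ as a coordinate on $\PP^1={\rm Proj}\,S$.

\begin{definition} A pair $P=(P^!\subset P^*)$ consists of a finitely generated
graded free $S$-module $P^*$ and a graded free submodule $P^!$ containing $EP^*$.
For two pairs, $\Hom^\bullet(P_1,P_2)$ is the graded $S$-module of all $S$-linear
maps $P_1^*\rightarrow P_2^*$ taking $P_1^!$ to $P_2^!$. Its elements of degree
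zero are the morphisms of pairs.
\end{definition}

The shift is normalized by $P[k]^n=P^{n+k}$. If a graded free module has a basis
in degrees $n_1,\ldots,n_r$, we call $-\sum_in_i$ its degree. The slope of a
non-zero pair is
$$\mu(P)=\frac{\deg P^*+\deg P^!}{2\,\rk P^*},$$
so that $\mu(P[k])=\mu(P)+k$. A subpair $G$ of $P$ is given by a graded submodule
$G^*\subset P^*$ with torsion free quotient, together with $G^!=G^*\cap P^!$.
Both modules are reflexive, hence free. The pair $P$ is called semistable (resp.
stable) if $\mu(G)\leq\mu(P)$ (resp. $\mu(G)<\mu(P)$) for all subpairs
$G\not=0,P$.\\[1ex]
These notions are the usual ones for parabolic bundles. Each pair is the sum of
its even and its odd part. An even pair is the same as a vector bundle ${\cal E}$
on $\PP^1$ with a subsheaf ${\cal E}^!$ containing ${\cal E}(-\sum_\chi z_\chi)$,
that is, with a subspace $V_\chi$ of each fibre ${\cal E}_{z_\chi}$. Subpairs
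correspond to subbundles. Give $V_\chi$ the weight $\frac12$ and
${\cal E}_{z_\chi}/V_\chi$ the weight $0$. Since
$\deg{\cal E}^!=\deg{\cal E}-\sum_\chi{\rm codim}\,V_\chi$, we have
$$\mu(P)=2\cdot\frac{\deg{\cal E}+\frac12\sum_\chi\dim V_\chi}{\rk{\cal E}}
-\dim R,$$
and the fraction is the parabolic slope of \cite{MS}.\\[1ex]
We can now define the pair of a monomial $\m$. For $k=1\ldots\nu$ and $l\geq1$,
consider the function
$$w\mapsto\sum_{w(b)=k}\xi_b^l$$
on $\Omega_\m$, and assign the weight $l$ to it. Let
$\Phi_p=\Phi_p^\m\subset\C^{\Omega_\m}$ be spanned by the products of such
functions of total weight at most $p$. Thus $\Phi_0$ consists of the constants,
and $\Phi_p=0$ for $p<0$. Define
$$H_\m=\bigoplus_{p,j\geq0}s^pt^j\Phi_p\subset S^{\Omega_\m},\qquad
e_\m(w)=\prod_{\chi\in\Xi_w}(t-z_\chi s).$$

\begin{definition} The pair associated to $\m$ is
$$P_\m=(e_\m H_\m\subset H_\m)[\dim X_\m].$$
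\end{definition}

To see that this is a pair, we interpret it geometrically. Let $T=T_1\times T_2$
be the product of two copies of $\C^*$, and identify $H_T^*({\rm pt})$ with $S$
by letting $s$ and $t$ correspond to the two projections. An element
$(u_1,u_2)\in T$ acts on $e_b$ by $u_1^{\xi_b}$, and on the $\alpha$-component of
$R$ by the induced conjugation, followed by multiplication with
$u_1^{-\gamma_\alpha}u_2$. Then $\chi$ is a weight vector of weight $t-z_\chi s$,
the group $T_2$ acts on $R$ by dilation, and $\pi_\m$ is equivariant.

\begin{lemma}\label{coh} Restriction to $\Omega_\m$ identifies
$H_T^*({\cal F}_\m)$ with $H_\m$, and the Euler class of the bundle $X_\m$ with
$e_\m$. In particular, $P_\m$ is a pair of rank $|\Omega_\m|$.
\end{lemma}

\proof The fixed point set of $T$ in ${\cal F}_\m$ is $\Omega_\m$, since the
$\xi_b$ are distinct. The equivariant cohomology of ${\cal F}_\m$ is free of rank
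$|\Omega_\m|$, so it embeds into $S^{\Omega_\m}$ by the localization theorem. As
an $S$-algebra, it is generated by the power sums in the Chern roots of the
tautological bundles $F^{k-1}/F^k$. These restrict to $s^l\sum_{w(b)=k}\xi_b^l$
at $w$, which gives $H_\m$. The Euler class of $X_\m$ restricts at $w$ to the
product of the weights of $Y_w$. It is not a zero divisor, and it divides the
Euler class $E$ of ${\cal F}_\m\times R$. \hb

As a parabolic bundle, $P_\m$ is therefore trivial over the affine line with
fibre $\C^{\Omega_\m}$. It is extended across infinity by means of the filtration
$\Phi_*$, and $V_\chi$ consists of the functions vanishing on all flags preserved
by $\chi$.

\section{Construction of a fully faithful functor}

We work in the equivariant derived category $D_T(R)$ of \cite{BL} and write
$\Ext_T^\bullet$ for its graded morphism spaces. Put
$${\cal L}_\m=(\pi_\m)_*\C_{X_\m}[\dim X_\m].$$
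By the decomposition theorem (\cite{BL}, 5.3), ${\cal L}_\m$ is a direct sum of
shifts of simple equivariant perverse sheaves. Let ${\cal B}_d$ be the set of
isomorphism classes of simple perverse sheaves occurring in this way for some
$\m$ of weight $d$, and write
\begin{equation}\label{dec}
{\cal L}_\m\simeq\bigoplus_{{\cal K}\in{\cal B}_d}\bigoplus_{k\in{\bf Z}}
{\cal K}[k]^{\oplus c(\m,{\cal K},k)}.
\end{equation}
Since $T$ is connected, equivariant perverse sheaves form a full subcategory of
all perverse sheaves, closed under subquotients. Hence neither ${\cal B}_d$ nor
the multiplicities depend on the choice of the $T$-action. Let ${\cal Q}_d$ be
the full subcategory of $D_T(R)$ of finite direct sums of shifts of objects of
${\cal B}_d$.\\[1ex]
Denote by $\iota$ the inclusion of $0$ into $R$. For ${\cal K}\in D_T(R)$, put
$$\V^*({\cal K})=H_T^*(R,{\cal K}),\qquad\V^!({\cal K})=H_T^*(\iota^!{\cal K}).$$
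There is a natural map $\V^!({\cal K})\rightarrow\V^*({\cal K})$. For
${\cal K}={\cal L}_\m$, it is the map from the cohomology of $X_\m$ with supports
in the zero section to the cohomology of $X_\m$. By the Thom isomorphism and
Lemma \ref{coh}, it is the inclusion defining $P_\m$. Passing to direct summands,
we obtain a functor $\V$ from ${\cal Q}_d$ to pairs, commuting with shifts, such
that $\V({\cal L}_\m)=P_\m$.

\begin{lemma}\label{free} The $S$-module $\Ext_T^\bullet({\cal L}_\n,{\cal L}_\m)$
is free. Its reduction modulo $(s,t)$ is the non-equivariant group
$\Ext^\bullet({\cal L}_\n,{\cal L}_\m)$.
\end{lemma}

\proof By adjunction and base change (\cite{CG}, 8.6.1), these groups are, up to
regrading, the equivariant and the ordinary Borel--Moore homology of
$Z=X_\m\times_RX_\n$. There are finitely many $G_d$-orbits in
${\cal F}_\m\times{\cal F}_\n$. Each of them is a bundle of affine spaces over a
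partial flag variety, and its inverse image in $Z$ is a vector bundle over it.
Thus $Z$ has no Borel--Moore homology in odd degrees. The spectral sequence
computing equivariant homology from ordinary homology degenerates, and both
claims follow. \hb

\begin{theorem}\label{ff} For all ${\cal K},{\cal K}'\in{\cal Q}_d$, the functor
$\V$ induces an isomorphism
$$\Ext_T^\bullet({\cal K},{\cal K}')\simeq
\Hom^\bullet(\V({\cal K}),\V({\cal K}')).$$
\end{theorem}

\proof It suffices to treat the map
$$\theta:\Ext_T^\bullet({\cal L}_\n,{\cal L}_\m)\rightarrow
\Hom^\bullet(P_\n,P_\m).$$
We show that $\theta$ becomes bijective after inverting either $E$ or $s$. We use
the following consequence of the long exact sequences: if the identity of the cone
of a morphism is annihilated by a power of a homogeneous element $f\in S$, then
this morphism induces isomorphisms on $\V^*$, $\V^!$ and all $\Ext_T^\bullet$
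after inverting $f$.\\[1ex]
The Euler class $E$ vanishes in $H_T^*(R\setminus0)$. Therefore it annihilates the
extension by zero of any equivariant complex on $R\setminus0$, and after inverting
$E$ we may replace ${\cal L}_\m$ by $\iota_*\iota^*{\cal L}_\m$. The complex
$\iota^*{\cal L}_\m$ is a sum of shifts of the constant sheaf on a point, since
its equivariant cohomology $H_\m$ is free. The same applies to $\n$. So the source
of $\theta$ becomes $\Hom_S(H_\n,H_\m)[E^{-1}]$, up to a shift. So does the
target, since $E\cdot\Hom_S(H_\n,H_\m)$ maps $H_\n$ to $e_\m H_\m$.\\[1ex]
The torus $T$ acts on ${\cal F}_\m\setminus\Omega_\m$ through $T_1$ and without
fixed points. Hence $s$ is nilpotent in the equivariant cohomology of this open
set, and in that of its inverse image in $X_\m$. After inverting $s$, we may
therefore replace $(\pi_\m)_*\C_{X_\m}$ by $\bigoplus_{w\in\Omega_\m}\C_{Y_w}$,
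and similarly for $\n$. The complex $\C_{Y_w}$ gives the pair
$(e_\m(w)S\subset S)$. For $w'\in\Omega_\n$ and $w\in\Omega_\m$, the group
$\Ext_T^\bullet(\C_{Y_{w'}},\C_{Y_w})$ is the equivariant cohomology of $Y_w$ with
supports in $Y_w\cap Y_{w'}$. It is freely generated by the Thom class, which acts
on $\V^*$ as multiplication by
$$g_{ww'}=\prod_{\chi\in\Xi_w\setminus\Xi_{w'}}(t-z_\chi s).$$
On the other hand, an element $g\in S$ satisfies $g\,e_\n(w')\in e_\m(w)S$ if and
only if it is divisible by $g_{ww'}$, because the $z_\chi$ are distinct. So
$\theta[s^{-1}]$ is bijective.\\[1ex]
The source $D$ of $\theta$ is free by Lemma \ref{free}, so $\theta$ is injective.
For $\varphi$ in the target, we have $s^n\varphi,E^n\varphi\in D$ for some $n$.
Since $s$ and $E$ are coprime, the equation $E^n(s^n\varphi)=s^n(E^n\varphi)$ in
the free module $D$ shows that $s^n\varphi\in s^nD$. The target is torsion free,
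hence $\varphi\in D$. \hb

In particular, the pairs $\V({\cal K})$ for ${\cal K}\in{\cal B}_d$ have only
scalar endomorphisms, and no two of them are isomorphic, even up to shift.

\section{Stability and the Harder--Narasimhan filtration}\label{stab}

We need the following consequences of M.~Saito's direct image theorem for
polarizable Hodge modules (\cite{Sa}, Th\'eor\`eme 5.3.1; compare also
\cite{dCM}):\\[1ex]
Let $f:Y\rightarrow\PP$ be a morphism from a smooth projective variety to a
projective space with hyperplane class $h$, and let ${\cal N}$ be a perverse
cohomology sheaf of $f_*{\bf R}_Y$. The groups $H^j(\PP,{\cal N})$ carry Hodge
structures which are subquotients of the cohomology of $Y$. For $j\geq0$, the map
$h^j:H^{-j}(\PP,{\cal N})\rightarrow H^j(\PP,{\cal N})$ is bijective. Finally,
there is an isomorphism from ${\cal N}$ to its Verdier dual such that, for the
induced pairing, the form $(x,h^jy)$ is up to sign a polarization of the primitive
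part $\ker h^{j+1}$ of $H^{-j}(\PP,{\cal N})$.\\[1ex]
If all cohomology classes of $Y$ are sums of classes of type $(p,p)$, these forms
on the primitive parts are thus definite.\\[1ex]
For a graded $S$-module $D$, we write $\overline{D}$ for the graded $\C[t]$-module
$D/sD$. For any pair $P$, the map $\overline{P^!}\rightarrow\overline{P^*}$ is
injective and becomes bijective after inverting $t$, since
$E\equiv t^{\dim R}$ modulo $s$. It follows that $P^*/P^!$ is a free
$\C[s]$-module of finite rank.

\begin{lemma}\label{hodge} Let ${\cal K}\in{\cal B}_d$, $P=\V({\cal K})$ and
$C=P^*/P^!$.
\begin{enumerate}
\item There is a basis $p_1,\ldots,p_r$ of $\overline{P^*}$, with $p_i$
homogeneous of degree $-a_i\leq0$, such that the elements $t^{a_i}p_i$ form a
basis of $\overline{P^!}$. In particular, $\mu(P)=0$. If ${\cal K}$ is not
supported at $0$, all $a_i$ are positive.
\item There is a homogeneous form $(\;,\;):C\times C\rightarrow\C[s]$,
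sesquilinear for the complex conjugation of $\C[s]$ fixing $s$, with the following
properties. The operator $t$ is self-adjoint, and for each $a>0$, the induced form
$(p,t^{a-1}p')$ on $\overline{C}$ is definite Hermitian on the span $V_a$ of the
$p_i$ with $a_i=a$.
\end{enumerate}
\end{lemma}

\proof If ${\cal K}$ is supported at $0$, then $P=(S\subset S)$ and there is
nothing to prove. Assume that it is not. The natural maps identify
$\overline{P^*}$ and $\overline{P^!}$ with the $T_2$-equivariant cohomology of
${\cal K}$ and of $\iota^!{\cal K}$, and they identify the further reductions
modulo $t$ with the cohomology of $\iota^*{\cal K}$ and of $\iota^!{\cal K}$. This
is clear for ${\cal L}_\m$ and passes to direct summands. By the support conditions
for an intersection complex, $\overline{P^*}$ is thus generated in negative
degrees and $\overline{P^!}$ in positive degrees. Hence
\begin{equation}\label{min}
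\overline{P^!}\subset t\overline{P^*}.
\end{equation}
Let $q:R\setminus0\rightarrow\PP(R)$ be the quotient by $T_2$. The restriction of
${\cal K}$ to $R\setminus0$ equals $q^*{\cal K}^\circ[1]$ for a $T_1$-equivariant
perverse sheaf ${\cal K}^\circ$. The long exact sequences for cohomology with
supports at $0$ give
$$C=H^*_{T_1}(\PP(R),{\cal K}^\circ)[1],\qquad
\overline{C}=H^*(\PP(R),{\cal K}^\circ)[1].$$
Here $t$ acts through a real class in $H^2_{T_1}(\PP(R))$ lifting $\pm h$. Choose
$\m$ such that ${\cal K}$ occurs in ${\cal L}_\m$, let $Y$ be the projectivization
of the vector bundle $X_\m$, and let $f:Y\rightarrow\PP(R)$ be induced by
$\pi_\m$. Then ${\cal K}^\circ$ is a direct summand of ${\cal N}\otimes\C$ for a
perverse cohomology sheaf ${\cal N}$ of $f_*{\bf R}_Y$.\\[1ex]
By the Lefschetz decomposition, $\overline{C}$ is a direct sum of modules
$\C[t]/(t^{a_i})$ with $a_i\geq1$, generated by primitive classes of degree
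$-a_i$. Lift these generators to homogeneous elements $p_i\in\overline{P^*}$. By
(\ref{min}), they give a basis of $\overline{P^*}/t\overline{P^*}$, and hence of
$\overline{P^*}$. The first part follows.\\[1ex]
The isomorphism from ${\cal N}$ to its dual is equivariant, since $T_1$ is
connected. By integration over $\PP(R)$, it defines an ${\bf R}[s]$-valued pairing
on $H^*_{T_1}(\PP(R),{\cal N})$. The operator $t$ is self-adjoint for this pairing,
and modulo $s$ the pairing is the non-equivariant one. We extend it sesquilinearly
to the complexification and restrict it to the summand $C$. Being a projective
bundle over a flag variety, $Y$ has only cohomology of type $(p,p)$. So the forms
on the primitive parts are definite, which proves the second part. \hb

We come to the main theorem.

\begin{theorem}\label{main} For each ${\cal K}\in{\cal B}_d$, the pair
$\V({\cal K})$ is stable of slope $0$.
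\end{theorem}

\proof We keep the notation of Lemma \ref{hodge}. A pair of rank one is stable, so
we can assume that all $a_i$ are positive. Put $V=\bigoplus_aV_a$, so that
$$\overline{P^*}=\bigoplus_a\C[t]\otimes V_a,\qquad
\overline{P^!}=\bigoplus_at^a\C[t]\otimes V_a.$$
Setting $t=1$ turns both modules into $V$. Let $G$ be a subpair of rank $r'$, where
$0<r'<r$. The modules $P^!/G^!\subset P^*/G^*$ are torsion free, so
$\overline{G^*}$ embeds into $\overline{P^*}$, and $\overline{G^!}$ embeds into
$\overline{P^!}$. For $t=1$, they give the same subspace $V'\subset V$, of
dimension $r'$.\\[1ex]
For an $r'$-element subset $U\subset\{1,\ldots,r\}$, let $p_U$ be the exterior
product of the $p_i$ for $i\in U$, and put $a_U=\sum_{i\in U}a_i$. Let
$\sum_Uc_Up_U$ be a generator of $\bigwedge^{r'}V'$. A suitably scaled homogeneous
generator of $\bigwedge^{r'}\overline{G^*}$ has the form $\sum_Uc_Ut^{n_U}p_U$ with
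$n_U\geq0$. Hence $\deg G^*=a_U-2n_U$ whenever $c_U\not=0$. The same argument
applies to $\overline{G^!}$ and the basis elements $t^{a_i}p_i$, which have degree
$a_i$. We obtain
\begin{equation}\label{ineq}
\deg G^*\leq\min_{c_U\not=0}a_U,\qquad\deg G^!\leq-\max_{c_U\not=0}a_U.
\end{equation}
Thus $\mu(G)\leq0$, and $P$ is semistable.\\[1ex]
Suppose now that $\mu(G)=0$. Then both inequalities in (\ref{ineq}) are equalities,
and $a_U$ takes the same value on all $U$ with $c_U\not=0$. The latter means that
$V'$ is stable under the one-parameter group defining the grading of $V$, that is,
$V'=\bigoplus_aV'_a$ with $V'_a\subset V_a$. Consider a homogeneous element
$\sum_at^{n_a}v_a$ of $\overline{G^*}$, where $v_a\in V_a$. We have
$\sum_av_a\in V'$, hence $v_a\in V'_a$ for all $a$. This gives the inclusions from
left to right in
$$\overline{G^*}=\bigoplus_a\C[t]\otimes V'_a,\qquad
\overline{G^!}=\bigoplus_at^a\C[t]\otimes V'_a,$$
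and they are equalities since ranks and degrees agree.\\[1ex]
The submodule $C'=G^*/G^!$ of $C$ is free over $\C[s]$, and by the above we have
$$\overline{C'}=\bigoplus_a\bigoplus_{j=0}^{a-1}t^jV'_a\subset\overline{C}.$$
In particular, $0\not=C'\not=C$. We claim that the form of Lemma \ref{hodge} is
non-degenerate on $\overline{C'}$. For degree reasons, $t^jV_a$ and $t^{j'}V_{a'}$
are orthogonal unless $2(j+j')=a+a'-2$. If this equation holds and $a\not=a'$, then
$j+j'\geq\min(a,a')$. The two spaces are then orthogonal as well, because $t$ is
self-adjoint and $t^aV_a=0$ in $\overline{C}$. If $a=a'$ and $j+j'=a-1$, the form
pairs $t^jV'_a$ and $t^{j'}V'_a$ perfectly, since a definite form remains definite
on a subspace. This proves the claim.\\[1ex]
The Gram determinant of a homogeneous $\C[s]$-basis of $C'$ is homogeneous and
non-zero modulo $s$, so it is a non-zero constant. Therefore
$$C=C'\oplus\{c\in C\, :\, (c,C')=0\}.$$
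This is a non-trivial decomposition of $C$ as a graded $S$-module, again because
$t$ is self-adjoint. By (\ref{min}), $0\rightarrow P^!\rightarrow P^*$ is the
minimal free resolution of $C$. So the pair $P$ is decomposable. But it has only
scalar endomorphisms by Theorem \ref{ff}, a contradiction. \hb

Applying $\V$ to (\ref{dec}), we get:

\begin{corollary}\label{hn} Each $P_\m$ is a direct sum of stable pairs of integral
slopes. The functor $\V$ takes the perverse truncation
${}^p\tau_{\leq-k}{\cal L}_\m$ to the term of slopes $\geq k$ in the
Harder--Narasimhan filtration of $P_\m$.
\end{corollary}

We denote by $\gr_kP_\m$ the subquotient of slope $k$ of this filtration. To compute
it, let $K=\C(z)$, viewed as an $S$-algebra via $s\mapsto1$, $t\mapsto z$. The
generic fibre $P_\m^*\otimes_SK$ equals $K^{\Omega_\m}$, and a subpair of $P_\m$
consists in each degree of all elements whose image lies in its generic fibre. We
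write $K\Phi_p$ for the span of $\Phi_p$ in $K^{\Omega_\m}$.

\begin{proposition}\label{formula} The term of slopes $\geq k$ in the
Harder--Narasimhan filtration of $P_\m$ has the generic fibre
$$W_k=\sum_{p+q=\dim{\cal F}_\m-k}K\Phi_p\cap e_\m\cdot K\Phi_q.$$
\end{proposition}

\proof For any pair $P$, let $U_n^*$ (resp. $U_n^!$) be the subspace of the generic
fibre spanned by the homogeneous elements of $P^*$ (resp. $P^!$) of degree at most
$n$. These subspaces are compatible with direct sums.\\[1ex]
Let $P=\V({\cal K})$ for some ${\cal K}\in{\cal B}_d$, and lift the two bases of
Lemma \ref{hodge} to homogeneous bases $(p_i^*)$ of $P^*$ and $(p_i^!)$ of $P^!$.
Given $a\in{\bf Z}$, the $p_i^*$ with $a_i\geq a$ and the $p_i^!$ with $a_i<a$ are
together linearly independent modulo $s$, and hence over $K$. So $U^*_{-a}$ and
$U^!_{a-1}$ are complementary. It follows that $U_n^*\cap U_{n'}^!=0$ for $n+n'<0$,
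and that
$$U^*_{-a}=U^*_{-a-1}\oplus(U^*_{-a}\cap U^!_a).$$
Consequently, for the pair $\V({\cal K})[l]$, the space
$\sum_{n+n'=-2k}U_n^*\cap U_{n'}^!$ is the whole generic fibre if $l\geq k$, and is
zero otherwise. For $P_\m$, this sum is therefore the generic fibre of the term of
slopes $\geq k$.\\[1ex]
All degrees in $P_\m$ have the parity of $\dim X_\m$, so only such $n,n'$ need to
be considered. We have $U_n^*=K\Phi_p$ for $n=2p-\dim X_\m$, and
$U^!_{n'}=e_\m\cdot K\Phi_q$ for $n'=2q+\dim X_\m-2\dim{\cal F}_\m$. The formula
follows. \hb

\remark The proofs in the last two sections use only that $X_\m$ is a homogeneous
subbundle of a trivial bundle over a flag variety, that $T_1$ has finitely many
fixed points in the flag variety, and that the weights of $T$ in $R$ are distinct.
Theorems \ref{ff} and \ref{main} thus hold for all collapsings
$G\times^PY\rightarrow R$, where $G$ is connected reductive and $R$ is a
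representation with one-dimensional weight spaces. This includes the components of
non-zero degree of ${\bf Z}$-graded semisimple Lie algebras.

\section{Relation to canonical bases}

Let ${\cal U}^+$ be the positive part of the quantized enveloping algebra attached
to the graph underlying $Q$. By (\cite{Lu}, 13.2.11 and 14.4), the canonical basis
of its weight space ${\cal U}^+_d$ consists of elements $b_{\cal K}$ for
${\cal K}\in{\cal B}_d$, and
$$E_\m:=E_{i_1}^{(a_1)}\cdots E_{i_\nu}^{(a_\nu)}
=\sum_{{\cal K},k}c(\m,{\cal K},k)\,v^k\,b_{\cal K}.$$
Here the order of the factors is that of (\cite{Re}, section 5).

\begin{theorem}\label{can} $\;$
\begin{enumerate}
\item The map $b_{\cal K}\mapsto\V({\cal K})$ is a bijection from the canonical
basis of ${\cal U}^+_d$ to the set of isomorphism classes of those stable pairs of
slope $0$ which, up to shift, are direct summands of some $P_\m$.
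\item The coefficient of $b_{\cal K}$ in $E_\m$ equals
$$\sum_k\dim\Hom(\V({\cal K})[k],\gr_kP_\m)\,v^k.$$
\item $E_\m$ belongs to the canonical basis if and only if $P_\m$ is stable.
\item The map $\pi_\m$ is semismall if and only if $P_\m$ is semistable. This holds
if and only if $K\Phi_p\cap e_\m\cdot K\Phi_q=0$ whenever
$p+q=\dim{\cal F}_\m-1$.
\end{enumerate}
\end{theorem}

\proof By Theorem \ref{main} and (\ref{dec}), $\gr_kP_\m$ is the direct sum of the
stable pairs $\V({\cal K})[k]$ with the multiplicities $c(\m,{\cal K},k)$. By
Theorem \ref{ff}, the space $\Hom(\V({\cal K}),\V({\cal K}'))$ has dimension one
for ${\cal K}={\cal K}'$, and is zero otherwise. Together with the Krull--Schmidt
theorem, this proves the first two parts. The complex ${\cal L}_\m$ is self-dual,
so the slopes occurring in $P_\m$ are symmetric about $0$. The third part follows.
For the last one, recall that $\pi_\m$ is semismall if and only if ${\cal L}_\m$ is
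perverse. By the symmetry, this is equivalent to the semistability of $P_\m$, and
also to $W_1=0$. \hb

Assume now that $Q$ is a Dynkin quiver. Then ${\cal B}_d$ consists of the
intersection complexes of the orbit closures $\overline{{\cal O}_M}$, and we denote
the corresponding stable pairs by ${\cal P}_M$. By (\cite{Re}, Theorem 2.2), a
directed partition of the positive roots provides an explicit monomial $\m(M)$ for
each $M$ such that $\pi_{\m(M)}$ is a desingularization of
$\overline{{\cal O}_M}$. The stable pairs can then be written down without any
recursion, and without splitting idempotents.

\begin{corollary} The pair ${\cal P}_M$ is the quotient of $\gr_0P_{\m(M)}$ by the
sum of the images of all morphisms $\gr_0P_{\m(N)}\rightarrow\gr_0P_{\m(M)}$, where
$N$ runs through the proper degenerations of $M$. The base change matrix from the
monomial basis $(E_{\m(M)})_M$ to the canonical basis has the entries
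$$\sum_k\dim\Hom({\cal P}_N[k],\gr_kP_{\m(M)})\,v^k.$$
\end{corollary}

\proof Since $\pi_{\m(M)}$ is a desingularization, $\gr_0P_{\m(M)}$ is the direct
sum of one copy of ${\cal P}_M$ and of pairs ${\cal P}_N$ for proper degenerations
$N$ of $M$. Each such ${\cal P}_N$ is a summand of $\gr_0P_{\m(N)}$, whereas
${\cal P}_M$ is not. As there are no non-zero morphisms between different
${\cal P}_N$, the first claim follows. The second one is contained in Theorem
\ref{can}. \hb

We return to an arbitrary quiver without loops. Let $\Gamma_d$ be the free product
of $\dim R_d$ groups of order two. We view it as the quotient of the fundamental
group of $\C\setminus\{z_\chi\, :\, \chi\in\Xi\}$ by the squares of the loops around
the points $z_\chi$.

\begin{corollary} There is an injection from the canonical basis of ${\cal U}_d^+$
to the set of equivalence classes of irreducible unitary representations of
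$\Gamma_d$. The representation attached to $b_{\cal K}$ has dimension
$\sum_j\dim H^j(\iota^*{\cal K})$, and the loop around infinity acts on it by a
scalar.
\end{corollary}

\proof The theorem of Mehta and Seshadri (\cite{MS}; see \cite{Bi} for curves of
arbitrary genus) states that stable parabolic bundles of parabolic degree zero
correspond bijectively to irreducible unitary representations of the fundamental
group of the complement of the marked points. A weight $\omega$ gives the
eigenvalue $\exp(2\pi\sqrt{-1}\,\omega)$ of the local monodromy.\\[1ex]
The pair $\V({\cal K})$ is indecomposable, so it is even or odd. Hence it defines a
stable parabolic bundle, up to twisting by ${\cal O}(1)$. Add the marked point
$\infty$, with a single weight $\omega\in[0,1)$. This does not affect stability, and
there is a unique choice of the twist and of $\omega$ for which the parabolic degree
vanishes. The corresponding representation factors through $\Gamma_d$, since the
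weights at the $z_\chi$ are $0$ and $\frac12$. It determines $\V({\cal K})$ up to
shift, and hence ${\cal K}$. Its dimension is the rank of $\V^*({\cal K})$, whose
reduction modulo $(s,t)$ is $H^*(\iota^*{\cal K})$. \hb

\section{Convolution algebras}

For a monomial $\m$, let $A_\m=H_*^{\rm BM}(X_\m\times_RX_\m)$ with the convolution
product. For a Dynkin quiver, $A_{\m(M)}$ is the algebra $A_M$ of (\cite{Re},
section 6). We recall from (\cite{CG}, 8.6.7 and 8.6.12) that $A_\m$ is isomorphic
to $\Ext^\bullet({\cal L}_\m,{\cal L}_\m)$, and that its simple modules are the
non-zero multiplicity spaces in (\ref{dec}), summed over $k$.

\begin{definition} For $k\in{\bf Z}$, let ${\cal A}^k$ be the space of
$\Omega_\m\times\Omega_\m$-matrices $\varphi(z)=\sum_{j\geq0}\varphi_jz^j$ over
$\C[z]$ such that
\begin{enumerate}
\item $\varphi_j(\Phi_p)\subset\Phi_{p+k-j}$ for all $p$ and $j$,
\item $\varphi(z_\chi)_{w,w'}=0$ for all $w,w'\in\Omega_\m$ and all
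$\chi\in\Xi_w\setminus\Xi_{w'}$.
\end{enumerate}
\end{definition}

\begin{theorem} There is an isomorphism of algebras
$$A_\m\simeq\bigoplus_{k\in{\bf Z}}{\cal A}^k/({\cal A}^{k-1}+z{\cal A}^{k-1}),$$
where the product on the right is induced by multiplication of matrices. The algebra
$A_\m$ has dimension $|\Omega_\m|^2=(\prod_id_i!/\prod_ka_k!)^2$ and is a flat
degeneration of a full matrix algebra. Its simple modules correspond bijectively to
the stable direct summands of $P_\m$, taken up to isomorphism and shift. The
dimension of a simple module is the total multiplicity of the corresponding summand.
\end{theorem}

\proof By Theorem \ref{ff} and Lemma \ref{free}, the algebra
$${\cal A}=\{\varphi\in\End_S(H_\m)\, :\, \varphi(e_\m H_\m)\subset e_\m H_\m\}$$
is free over $S$, and ${\cal A}/(s,t){\cal A}\simeq A_\m$. After inverting $E$, it
becomes $\End_S(H_\m)[E^{-1}]$. This gives the dimension and the degeneration.\\[1ex]
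We have $H_\m[s^{-1}]=\C[s^{\pm1},t]^{\Omega_\m}$. An endomorphism of this module of
degree $2k$ has the form $\varphi=\sum_j\varphi_js^{k-j}t^j$ for constant matrices
$\varphi_j$. By the definition of $H_\m$, it preserves $H_\m$ if and only if the
first condition holds. In this case, $\varphi$ belongs to ${\cal A}$ if and only if
$e_\m^{-1}\varphi e_\m$ preserves $H_\m$. Since $H_\m$ is free, this can be tested
after inverting $E$ and after inverting $s$. The first test is always passed, as
$e_\m$ becomes a unit. The second one requires $e_\m(w)$ to divide
$\varphi_{w,w'}e_\m(w')$ for all $w,w'$, which is the second condition. So
${\cal A}^k$ is the component of degree $2k$ of ${\cal A}$. Multiplication by $s$
corresponds to the inclusion ${\cal A}^{k-1}\subset{\cal A}^k$, and multiplication
by $t$ corresponds to multiplication by $z$. This proves the isomorphism. The
statement on simple modules follows from Theorem \ref{can}. \hb

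\example We recover the relations found in (\cite{Re}, section 6). Let $Q$ be the
quiver $i\rightarrow j$, let $d=mi+nj$ with $m,n\geq1$, and let $M$ be a map of rank
one. We take $\m=((j,i,j),(n-1,m,1))$, so that ${\cal F}_\m=\PP^{n-1}$ and
$\Omega_\m=J_j$. Choose $\gamma=0$. The algebra $H_\m$ is generated by the function
$x:c\mapsto\xi_cs$, and
$$H_\m=S[x]/\prod_{c\in J_j}(x-\xi_cs),\qquad e_\m=\prod_{b\in J_i}(x+t-\xi_bs).$$
Let $\int:H_\m\rightarrow S$ be the coefficient of $x^{n-1}$ with respect to the
basis $1,\ldots,x^{n-1}$. Both the multiplication by $x$ and the operator
$y:f\mapsto e_\m\int f$ belong to ${\cal A}$. We have $yx^ky=(\int x^ke_\m)\,y$.
Moreover, $\sum_{p+q=n-1}x^p\int x^q$ is congruent to the identity modulo
$s\End_S(H_\m)$, and $e_\m\End_S(H_\m)\subset{\cal A}$. Reducing modulo $(s,t)$, we
obtain the relations
$$x^n=0,\qquad yx^ky=\delta_{k,n-m-1}\,y,\qquad x^m=\sum_{p+q=n-1}x^pyx^q$$
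in $A_M$. The desingularization is small for $m\geq n$, and $P_\m$ is then stable of
rank $n$. For $m<n$, the pair $P_\m$ is the direct sum of the stable pair
${\cal P}_M$, which has rank $m$, and of $n-m$ pairs of rank one. The latter are the
images of the orthogonal idempotents $x^pyx^{n-m-1-p}$ for $p=0\ldots n-m-1$, lifted
from $A_M$ to ${\cal A}$, and their slopes are $n-m-1-2p$.

\end{document}
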